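\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\title{Bosonization and the absence of replica symmetry breaking\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Edwards-Anderson spin glass on $\Z^2$ has no replica symmetry breaking
at any positive temperature, for any non-constant i.i.d.\ couplings. Almost every state in
a translation-covariant metastate consists of one pure state and its spin flip, and the
thermal fluctuations of the link overlap vanish. The proof switches paths between a pair of replicas in
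infinite volume.
\end{abstract}

\section{Introduction}

The Edwards-Anderson model (\cite{EA}) is the nearest neighbor Ising model with independent
random couplings of both signs. Its mean-field version exhibits {\em replica symmetry
breaking}: at low temperature the Gibbs measure splits into infinitely many states, and the
overlap of two independent samples (replicas) remains random in the large volume limit
(\cite{MPV,Pan}). Whether this happens on a lattice is a central question about spin glasses,
on which the mean-field and droplet (\cite{FH}) pictures disagree. In the plane the expected
answer is no.

The question has two standard formulations. In finite volume, one asks whether the link
overlap of two replicas has macroscopic thermal fluctuations. In infinite volume, one
considers a {\em metastate} (\cite{AW,NS97}), a probability distribution on Gibbs measures
obtained as a limit of finite systems. One asks whether it charges mixtures of pure states
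that are not related by the global spin flip (\cite{NS97,Read}).

At high temperature the Gibbs measure is unique (\cite{New}). For the random field
ferromagnet, replica symmetry breaking was excluded in \cite{Cha} by means of the FKG
inequality, which fails for spin glasses. For the Edwards-Anderson model, a state is known
under suitable assumptions to contain either one pair of pure states or infinitely many
(\cite{ANS}). In two dimensions and at zero temperature, two states of a metastate differ
along at most one domain wall (\cite{NS01}), and uniqueness holds in the half-plane
(\cite{ADNS}). Another line of work, for continuous coupling distributions, argues against
incongruent states in the plane through the fluctuations of free energy differences
(\cite{ANSW}, and more recently \cite{NS24}).

One step of our argument parallels the exact bosonization of Dub\'edat (\cite{Dub}). There, a pair of
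independent planar Ising models is mapped by a Fourier transform (abelian duality) to a model
of conserved arrows, and squares of Ising correlators become correlators of a height function.
This has been a productive tool for ferromagnets (eg \cite{BdT,AHL}). Two replicas of a spin
glass form such a pair, and conservation of arrows does not depend on the signs of the
couplings. For a mixture of infinite-volume states conservation can fail, because arrows may
escape to infinity. We show that it survives if the two replicas differ along at most one
infinite wall. The laws of $n$ well separated bonds under the pure states then span a space of
dimension $O(n^2)$, whereas replica symmetry breaking requires exponential dimension.

This settles both formulations on $\Z^2$ at every positive temperature. Almost every Gibbs
measure in a metastate is a mixture of one pure state and its spin flip
(Theorem \ref{Thm:pure}). The thermal variance of the link overlap tends to zero for free,
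periodic or fixed boundary conditions (Theorem \ref{Thm:overlap}). In addition, a metastate
contains at most $O(\eps^{-4}\log^2(2/\eps))$ states at mutual distance $\eps$
(Theorem \ref{Thm:size}). The couplings need only be i.i.d.\ and non-constant. No continuity,
symmetry or moment condition is imposed, so the $\pm J$ model is included.

Sect.~2 derives the bosonization identities for a fixed Gibbs measure with arbitrary couplings.
Sect.~3 applies them to random couplings and proves the three theorems. Sect.~4 compares the
argument with earlier ones and says what is left open.

\section{Bosonization rules for two replicas}

\subsection{Mappings}

Let $E$ be the edge set of $\Z^2$. In this section $J=(J_e)_{e\in E}$ is any family of real
numbers; the inverse temperature is absorbed in $J$. For $\sigma\in\{\pm1\}^{\Z^2}$ and
$e=(uv)$, the {\em bond variable} is $b_e=\sigma_u\sigma_v$. A Gibbs measure for $J$ is a
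probability measure satisfying the DLR equations for the weight $\exp(\sum_eJ_eb_e)$. We write
$\rho(g)$ for the integral of $g$ under $\rho$, and $b_A=(b_e)_{e\in A}$. Fix a Gibbs measure
$\rho$, not necessarily extremal.

\medskip
{\bf From spins to walls.}

Add to each face of $\Z^2$ its SW-NE diagonal, with coupling $0$. This gives a triangular
lattice, whose dual $H$ is hexagonal. The edge of $H$ dual to $e$ receives the weight
$w=e^{-2J_e}>0$. Let $\omega=\omega(\sigma)$ be the set of edges of $H$ that separate opposite
spins. Every vertex of $H$ has degree $0$ or $2$ in $\omega$, so the components of $\omega$
(the {\em walls}) are simple loops and simple bi-infinite paths.

For a finite set of edges $F$, put
$$w_F(\omega)=\prod_{a\in F\setminus\omega}w(a)\prod_{a\in F\cap\omega}w(a)^{-1},$$
so that $w_{F\sd F'}(\omega)=w_F(\omega)w_{F'}(\omega\sd F)$. If $F$ is a finite even subgraph
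of $H$, the map $\omega\mapsto\omega\sd F$ amounts to flipping finitely many spins. The DLR
equations therefore give, for $g\geq0$,
\begin{equation}\label{eq:DLR}
\rho\big(g(\omega\sd F)\big)=\rho\big(g(\omega)w_F(\omega)\big).
\end{equation}

Let $\sigma,\sigma'$ be independent samples of $\rho$. Then
$\omega(\sigma)\sd\omega(\sigma')=\omega(\sigma\sigma')$. We say that $\rho$ has the
{\em one-wall property} if this set has almost surely at most one infinite component. The
property passes to every measure that is absolutely continuous with respect to $\rho$.

\medskip
{\bf Opening a slit.}

Let $\gamma$ be a simple path in $\Z^2$ with edges $e_1,\dots,e_m$. Cut each of the $m$ dual
edges where it crosses $\gamma$, and give each half the square root of the original weight.
The resulting graph is connected. Its $2m$ free ends are called {\em terminals}. Number them
$1,\dots,2m$ in the order in which they are met when going around $\gamma$, in such a way that
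$i$ and $i'=2m+1-i$ come from $e_i$.

A {\em configuration} is a set $\omega$ of edges and half-edges with even degree at each vertex
of $H$. Let $\partial\omega$ be the set of terminals it reaches. The original wall
configurations are those for which $\partial\omega$ has the form $I\cup I'$, where
$I\subset\{1,\dots,m\}$ and $I'=\{i':i\in I\}$.

For each set $S$ of terminals of even size, choose a finite configuration $F_S$ with
$\partial F_S=S$. Define a finite measure on configurations by
$$\hat\rho(g)=\sum_S\rho\big(\ind_{\partial\omega=\emptyset}\,w_{F_S}(\omega)\,
g(\omega\sd F_S)\big).$$
For every finite configuration $F$, with or without terminals, we have
\begin{equation}\label{eq:DLRslit}
\hat\rho\big(g(\omega\sd F)\big)=\hat\rho\big(g(\omega)w_F(\omega)\big).
\end{equation}
Indeed, $F_S\sd F\sd F_{S\sd\partial F}$ reaches no terminal. Applying \eqref{eq:DLR} to this
set turns the term $S$ on the left of \eqref{eq:DLRslit} into the term $S\sd\partial F$ on the
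right.

Set $\Psi(S)=\hat\rho(\partial\omega=S)$, which is positive for $|S|$ even. When $S=I\cup I'$,
the set $F_S$ is an even subgraph of $H$, and \eqref{eq:DLR} gives
\begin{equation}\label{eq:glue}
\Psi(I\cup I')=\rho\big(\{i:b_{e_i}=-1\}=I\big).
\end{equation}

\medskip
{\bf From two replicas to arrows.}

Assume from now on that $\rho$ has the one-wall property. Consider a pair $(\omega,\omega')$
under $\hat\rho\otimes\hat\rho$, and let $D=\omega\sd\omega'$. Fix a nonempty set of terminals
$U=\{p_1<\dots<p_{2k}\}$. For $S\subset U$ of even size, let
$$f(S)=\Psi(S)\Psi(U\setminus S)
=(\hat\rho\otimes\hat\rho)(\partial\omega=S,\ \partial D=U),$$
and let $f(S)=0$ for $S$ of odd size.

On $\{\partial D=U\}$, the components of $D$ that start from $U$ are disjoint simple paths.
Each of them either joins two points of $U$ or goes to infinity. By the definition of
$\hat\rho$ and the one-wall property, $D$ differs by a finite set from a collection of walls
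of which at most one is infinite. Hence at most two of these paths go to infinity. Since $|U|$
is even, their number is $0$ or $2$. If it is $2$, we pair their starting points and call this
pair {\em marked}.

We thus obtain a pairing $\pi$ of $U$, with at most one marked pair. It is realized by disjoint
arcs in the Riemann sphere cut along $\gamma$, which is a disk; the marked arc passes through
$\infty$. So $\pi$ is non-crossing, and it pairs $p_a$ with $p_c$ only if $a-c$ is odd.

Write $f=\sum_\pi f_\pi$ according to the value of $\pi$, including its mark. We claim that
\begin{equation}\label{eq:switch}
f_\pi(S\sd\{p,q\})=f_\pi(S)\qquad\text{for every pair $\{p,q\}$ of $\pi$.}
\end{equation}
Suppose first that the pair is unmarked, and decompose according to the finite path
$P\subset D$ that joins $p$ to $q$. The map
$(\omega,\omega')\mapsto(\omega\sd P,\omega'\sd P)$ preserves $D$. Each edge of $P$ belongs to
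exactly one of $\omega,\omega'$, so $w_P(\omega)w_P(\omega')=1$. Then \eqref{eq:switch} follows
from \eqref{eq:DLRslit}. Next, exchanging $\omega$ and $\omega'$ preserves $D$ and
$\hat\rho\otimes\hat\rho$, so $f_\pi(S\sd U)=f_\pi(S)$. Combining this with \eqref{eq:switch}
for all the unmarked pairs gives \eqref{eq:switch} for the marked pair.

We now apply abelian duality as in \cite{Dub}. For $\eps\in\{\pm1\}^U$ let
$$\hat f(\eps)=\sum_{S\subset U}f(S)\prod_{p\in S}\eps_p,$$
and regard $\nu_a=(-1)^a\eps_{p_a}$ as an arrow at $p_a$, pointing towards or away from the
slit. By \eqref{eq:switch}, $\hat f_\pi(\eps)$ vanishes unless $\eps$ is constant on each pair
of $\pi$. In that case the two arrows of each pair are opposite. Consequently
$$\Big(\sum_{a=1}^{2k}\nu_a\Big)\hat f(\eps)=0\qquad\text{for all }\eps.$$
In other words, the arrows are the increments of a height function that is single-valued around
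the slit. For $k=2$ this is the six-vertex rule: sources and sinks have weight zero.

Expand the last identity in characters of $\{\pm1\}^U$. The coefficient of $\eps_{p_1}$ is
$\sum_a(-1)^af(\{p_1\}\sd\{p_a\})$, so
$$\Psi(\emptyset)\Psi(U)=\sum_{a=2}^{2k}(-1)^a\,\Psi(\{p_1,p_a\})\,
\Psi(U\setminus\{p_1,p_a\}).$$
This is the recursion that defines the Pfaffian. By induction on $k$ we have proved:

\begin{Lem}[Conservation of arrows]\label{Lem:Wick}
Let $\rho$ be a Gibbs measure with the one-wall property. Let $G$ be the antisymmetric matrix
with $G_{pq}=\Psi(\{p,q\})/\Psi(\emptyset)$ for $p<q$. Then
$\Psi(U)=\Psi(\emptyset)\Pf(G_U)$ for every set $U$ of terminals of even size.
\end{Lem}

\subsection{Squares of correlators}

Let $\mathsf L$ be the matrix $G$ with its indices reordered as $1,1',2,2',\dots,m,m'$. Let
$\mathsf L_I$ be its restriction to $I\cup I'$. The reordering induces an even permutation of
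each set $I\cup I'$. By \eqref{eq:glue} and Lemma \ref{Lem:Wick}, the set $\{i:b_{e_i}=-1\}$
equals $I$ with probability $\Psi(\emptyset)\Pf(\mathsf L_I)$.

Let $\mathsf J$ be block diagonal with $m$ blocks
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For positive $z_1,\dots,z_m$,
let $\mathsf Z={\rm diag}(z_1,z_1,\dots,z_m,z_m)$. Expanding the Pfaffian of a sum gives
$$\sum_I\Pf(\mathsf L_I)\prod_{i\in I}z_i
=\Pf(\mathsf J+\mathsf Z^{1/2}\mathsf L\mathsf Z^{1/2}).$$
Since $\mathsf Z$ commutes with $\mathsf J$, the square of the right side is
$\det(\mathsf J+\mathsf Z\mathsf L)$. At $\mathsf Z=1$ it equals $\Psi(\emptyset)^{-2}\neq0$.
With $\mathsf M=\mathsf L(\mathsf J+\mathsf L)^{-1}$ we get
\begin{equation}\label{eq:square}
\rho\Big(\prod_{i:\,b_{e_i}=-1}z_i\Big)^2=\det\big(1+(\mathsf Z-1)\mathsf M\big).
\end{equation}

Let $A$ consist of $n$ edges of $\gamma$, and set $z_i=1$ for $e_i\notin A$. The right side of
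\eqref{eq:square} then involves only a $2n\times2n$ block of $\mathsf M$. The generating
function of $b_A$ is its square root, normalized to be $1$ at $z=1$. The Taylor coefficients of
this square root at $z=1$ are universal polynomials in the $4n^2$ entries of the block.

Call a finite set $A\subset E$ {\em sparse} if the midpoints of its edges have abscissae that
differ pairwise by at least $4$. Such a set lies on a simple path, obtained by visiting its
edges from left to right. Thus:

\begin{Lem}\label{Lem:param}
For each $n$ there is a polynomial map $\Phi_n:\R^{4n^2}\to\R^{2^n}$ with the following
property. For any couplings, any Gibbs measure $\rho$ with the one-wall property and any sparse
set $A$ of $n$ edges, the law of $b_A$ under $\rho$ lies in the image of $\Phi_n$.
\end{Lem}

\subsection{Mixtures}

Suppose that $\rho=\int\eta\,\mu(d\eta)$ is a mixture of Gibbs measures for $J$, and that $\rho$
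has the one-wall property. For a probability density $g$ with respect to $\mu$, the measure
$\rho_g=\int\eta\,g(\eta)\mu(d\eta)$ is Gibbs and absolutely continuous with respect to $\rho$.
Hence it also has the one-wall property.

As $g$ varies, the laws of $b_A$ under $\rho_g$ form a {\em convex} subset of the image of
$\Phi_n$. That image has Hausdorff dimension at most $4n^2$, since $\Phi_n$ is locally
Lipschitz. So the convex set has dimension at most $4n^2$, and its linear span $V$ has dimension
at most $4n^2+1$. A linear form that vanishes on $V$ integrates to zero against every $g\mu$, so
it vanishes on the law of $b_A$ under $\mu$-almost every $\eta$. We have obtained:

\begin{Lem}[Dimension bound]\label{Lem:dim}
Let $\rho=\int\eta\,\mu(d\eta)$ be a mixture of Gibbs measures for $J$, and assume that $\rho$
has the one-wall property. Let $A$ be a sparse set of $n$ edges. There is a linear subspace of
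$\R^{2^n}$ of dimension at most $4n^2+1$ that contains the law of $b_A$ under $\eta$ for
$\mu$-almost every $\eta$.
\end{Lem}

\section{Asymptotic analysis}

\subsection{Boundary conditions and metastates}\label{ss:meta}

From now on the couplings are i.i.d., with a law $p$ on $\R$ that is not a point mass. For a
finite $A\subset E$, $y\in\R^A$ and a probability measure $\rho$ on spins, set
$$Z_\rho(y)=\rho\big(e^{\sum_{e\in A}y_eb_e}\big),\qquad
T_y\rho=Z_\rho(y)^{-1}e^{\sum_{e\in A}y_eb_e}\rho,\qquad \rho^A=T_{-J_A}\rho.$$
If $\rho$ is Gibbs for $J$, the {\em cavity measure} $\rho^A$ is Gibbs for the couplings in which
$J_A$ is replaced by $0$. Following \cite{AW}, we call {\em metastate} the law of a random pair
$(J,\Gamma)$ such that:
\begin{enumerate}
\item[(M1)] $J$ is i.i.d.\ with law $p$, and $\Gamma$ is almost surely a Gibbs measure for $J$;
\item[(M2)] the law of $(J,\Gamma)$ is invariant under translations of $\Z^2$;
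\item[(M3)] for each finite $A$, $J_A$ is independent of $(J_{E\setminus A},\Gamma^A)$.
\end{enumerate}
Condition (M3) is coupling covariance, in a form that also suits discrete $p$.

Metastates arise as follows. Let $\gamma_L$ be the Gibbs measure in
$\Lambda_L=[-L,L]^2\cap\Z^2$ with free, periodic or fixed boundary conditions, chosen
independently of $J$. Extend it by $+$ spins outside $\Lambda_L$, and translate $(J,\gamma_L)$
by a uniform point of $\Lambda_L$. The resulting laws are tight, and every subsequential limit is
a metastate. Indeed, (M2) comes from the averaging. Outside an event of probability $o(1)$, any
given finite set lies in the interior of the translated box. There the DLR equations hold, and
the cavity measure does not depend on $J_A$. Both facts pass to the limit, because the DLR kernels
and $(J,\rho)\mapsto\rho^A$ are continuous.

We use the extremal decomposition (\cite{Geo}, Chapter 7). Every Gibbs measure has a unique
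representation $\Gamma=\int\rho\,\mu_\Gamma(d\rho)$ by extremal Gibbs measures ({\em pure
states}), and a Gibbs measure is extremal if and only if it is tail trivial. The decomposition is
measurable and commutes with translations. Given $(J,\Gamma)$, we sample a pure state $\rho$ from
$\mu_\Gamma$. The triple $(J,\Gamma,\rho)$ is then translation invariant in law.

The map $T_y$ preserves tail triviality, and $\Gamma=T_{J_A}\Gamma^A$. By uniqueness of the
decomposition, the conditional law of $\eta=\rho^A$ given $(J,\Gamma)$ is
\begin{equation}\label{eq:tilt}
\frac{Z_\eta(J_A)}{Z_{\Gamma^A}(J_A)}\,\mu_{\Gamma^A}(d\eta).
\end{equation}

Finally, let $\mathcal F_{e,r}$ be generated by the spins at distance at least $r$ from $e$, and
put $\chi_r(\rho,e)=\rho\big(|\rho(b_e|\mathcal F_{e,r})-\rho(b_e)|\big)$. For bounded
$\mathcal F_{e,r}$-measurable $W$,
\begin{equation}\label{eq:cluster}
|\rho(b_eW)-\rho(b_e)\rho(W)|\leq\|W\|_\infty\,\chi_r(\rho,e).
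\end{equation}
If $\rho$ is tail trivial, then $\chi_r(\rho,e)\to0$ as $r\to\infty$ by backward martingale
convergence.

\subsection{Infinite walls}

The Burton-Keane theorem (\cite{BK}, see also \cite{GKN}) states that a translation invariant
site percolation with finite energy has almost surely at most one infinite cluster. Finite energy
means that, given all the other sites, each site takes both values with positive probability
almost surely. Ergodicity is not required. The proof is the same on the triangular lattice as on
$\Z^2$.

Let $(J,\rho_1,\dots,\rho_K)$ be translation invariant in law, with each $\rho_j$ a Gibbs measure
for $J$. Fix $j,k$, possibly equal, and sample $(\sigma,\sigma')$ from $\rho_j\otimes\rho_k$. The
field $\tau=\sigma\sigma'$ is translation invariant. It has finite energy, as one sees by
conditioning on $J$, $\rho_j$, $\sigma'$ and all spins of $\sigma$ but one. So on the triangular
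lattice $\tau$ has at most one infinite cluster of each sign.

Each side of an infinite wall of $\tau$ is bordered by an infinite cluster, and clusters do not
cross walls. Two infinite walls would cut the plane into three regions, each containing an
infinite cluster. This is impossible. Hence:

\begin{Lem}\label{Lem:wall}
In this situation, $\frac1K\sum_j\rho_j$ has the one-wall property almost surely. In particular,
for a metastate $(J,\Gamma)$, the measure $\Gamma$ and all its cavity measures have the one-wall
property almost surely.
\end{Lem}

\subsection{Pure states}\label{ss:pure}

Fix a metastate and an edge $e$. Let $t_f=\tanh J_f$ and $\bar t_f=t_f-\E t_f$ for $f\in E$. We
study
$$\kappa=\E\big[\bar t_e\,\rho^{\{e\}}(b_e)\big].$$
It measures how much the sampled pure state reveals about $J_e$ once this coupling has been
removed.

\medskip
{\bf One coupling.}

Condition on $(J_{E\setminus\{e\}},\Gamma^{\{e\}})$. Write $m=\eta(b_e)$, and let
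$\langle\cdot\rangle$ denote the average over $\eta$ under $\mu_{\Gamma^{\{e\}}}$. Since
$Z_\eta(J_e)=(1+t_em)\cosh J_e$, formula \eqref{eq:tilt} shows that the mean of
$\rho^{\{e\}}(b_e)$, given also $J_e$, is $\psi(t_e)$, where
$$\psi(t)=\frac{\langle m\rangle+t\langle m^2\rangle}{1+t\langle m\rangle},\qquad
\psi'(t)=\frac{\langle m^2\rangle-\langle m\rangle^2}{(1+t\langle m\rangle)^2}
\geq\frac{\langle m^2\rangle-\langle m\rangle^2}4.$$
By (M3), $t_e$ is independent of the conditioning. For an independent copy $t'$ of $t_e$, the
conditional covariance of $t_e$ and $\psi(t_e)$ is half the mean of
$(t_e-t')(\psi(t_e)-\psi(t'))$. Therefore
\begin{equation}\label{eq:lower}
\kappa\geq\tfrac14\Var(t_e)\,\E\big[\langle m^2\rangle-\langle m\rangle^2\big],
\qquad\text{with }\Var(t_e)>0.
\end{equation}

\medskip
{\bf Many distant couplings.}

Fix $n\geq1$. For an integer $R\geq4$ let $A=\{e+(iR,0):1\leq i\leq n\}$, which is sparse. Put
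$$X=\sum_{f\in A}\bar t_f\,\rho^A(b_f).$$
For $f\in A$ we have $\rho^A(b_f)=\rho^{\{f\}}(b_fW)/\rho^{\{f\}}(W)$, where
$W=\exp(-\sum_{f'\in A\setminus\{f\}}J_{f'}b_{f'})$. By \eqref{eq:cluster},
$$|\rho^A(b_f)-\rho^{\{f\}}(b_f)|\leq e^{2\sum_{f'\in A}|J_{f'}|}\,
\chi_{R-2}(\rho^{\{f\}},f).$$
The law of the first factor does not depend on $R$. By translation invariance, the second factor
has the law of $\chi_{R-2}(\rho^{\{e\}},e)$, which tends to $0$ almost surely. So the left side,
which is at most $2$, tends to $0$ in $L^1$. Thus
\begin{equation}\label{eq:limit}
\lim_{R\to\infty}\E X=n\kappa.
\end{equation}

\medskip
{\bf An upper bound from the dimension.}

Keep $R$ fixed and condition on $(J_{E\setminus A},\Gamma^A)$. Write $\mu=\mu_{\Gamma^A}$ and
$d=4n^2+1$. By (M3) and \eqref{eq:tilt}, the pair $(y,\eta)=(J_A,\rho^A)$ has law
$$\ell_\eta(y)\,p^{\otimes A}(dy)\,\mu(d\eta),\qquad \ell_\eta=Z_\eta/Z_{\Gamma^A},$$
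and the marginal law of $y$ is $p^{\otimes A}$. The function $Z_\eta$ depends linearly on the law
of $b_A$ under $\eta$. By Lemmas \ref{Lem:wall} and \ref{Lem:dim}, after discarding a $\mu$-null
set, the functions $\ell_\eta$ lie in a space of dimension at most $d$. The same is true of the
conditional densities of $y$ given $\eta$,
$$h_\eta=\ell_\eta\Big/\int\ell_\eta\,dp^{\otimes A}.$$

The $h_\eta$ form a bounded subset of a finite-dimensional subspace of $L^1(p^{\otimes A})$. Choose
among them a basis $h_1,\dots,h_{d'}$ of their span, $d'\leq d$, whose determinant is in absolute
value at least half of the supremum over all such choices. By Cramer's rule, each $h_\eta$ is a
combination of the $h_j$ with coefficients in $[-2,2]$. Hence
$$h_\eta\leq h:=2\sum_jh_j,\qquad \int h\,dp^{\otimes A}\leq2d.$$

Let $\E'$ denote the conditional expectation, and let $\lambda>0$. Recall that
$X=\sum_f\bar t_f\,\eta(b_f)$. For fixed $\eta$, under $p^{\otimes A}$, this is a sum of $n$
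independent centered variables, each with range of length at most $2$. Hoeffding's lemma gives
$\int e^{\lambda X}dp^{\otimes A}\leq e^{\lambda^2n/2}$. Therefore
$$\E'\big[e^{\lambda X}/h(y)\big]\leq\E'\big[e^{\lambda X}/h_\eta(y)\big]\leq e^{\lambda^2n/2}.$$
Two applications of Jensen's inequality yield
$$\lambda\,\E'X\leq\frac{\lambda^2n}2+\E'\log h(y)\leq\frac{\lambda^2n}2+\log(2d).$$
Optimizing over $\lambda$ gives $\E X\leq\sqrt{2n\log(2d)}$, for every $R$. With
\eqref{eq:limit},
$$n\kappa\leq\sqrt{2n\log(8n^2+2)}\qquad\text{for all }n.$$
So $\kappa\leq0$. By \eqref{eq:lower}, $m=\eta(b_e)$ is almost surely constant under
$\mu_{\Gamma^{\{e\}}}$. Since $\rho(b_e)=(m+t_e)/(1+t_em)$, we conclude that almost surely
\begin{equation}\label{eq:means}
\rho(b_e)=\Gamma(b_e)\qquad\text{for all $e\in E$ and $\mu_\Gamma$-almost every $\rho$.}
\end{equation}

\medskip
{\bf From bonds to all even observables.}

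Let now $A$ be any finite set of edges, and condition again on $(J_{E\setminus A},\Gamma^A)$. Call
$y\in\R^A$ {\em good} if $T_y\eta(b_e)=T_y\Gamma^A(b_e)$ for all $e\in A$ and
$\mu_{\Gamma^A}$-almost every $\eta$. By (M3), \eqref{eq:tilt} and \eqref{eq:means},
$p^{\otimes A}$-almost every $y$ is good. Take two independent samples $y^0,y^1$ of
$p^{\otimes A}$. With positive probability $y^0_e\neq y^1_e$ for all $e$, and almost surely every
point of
$$Y=\prod_{e\in A}\{y^0_e,y^1_e\}$$
is good. Fix such a set $Y$.

Increasing the coordinate $y_e$ by $s$ multiplies $Z_\eta(y)$ by
$\cosh s+T_y\eta(b_e)\sinh s$. If $y$ is good, $Z_{\Gamma^A}(y)$ is multiplied by the same factor.
Hence $Z_\eta/Z_{\Gamma^A}$ is constant on $Y$, for almost every $\eta$. The $2^{|A|}$ functions
$\exp(\sum_ey_eb_e)$, $y\in Y$, form a basis of the functions on $\{\pm1\}^A$. So the laws of $b_A$
under $\eta$ and $\Gamma^A$ are proportional, hence equal. Applying $T_{J_A}$, we see that $b_A$
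has the same law under $\rho$ and under $\Gamma$.

Write $\bar\rho$ for the image of $\rho$ under $\sigma\mapsto-\sigma$. Every local function
invariant under this flip is a function of some $b_A$. Thus $\rho+\bar\rho=\Gamma+\bar\Gamma$ for
$\mu_\Gamma$-almost every $\rho$. By uniqueness of the extremal decomposition, $\mu_\Gamma$ is
carried by a single pair $\{\rho,\bar\rho\}$. This proves:

\begin{Thm}[No replica symmetry breaking]\label{Thm:pure}
Let the couplings on $\Z^2$ be i.i.d., real and non-constant, and let $(J,\Gamma)$ be a metastate.
Almost surely, there are a pure state $\rho$ and $\lambda\in[0,1]$ such that
$$\Gamma=\lambda\rho+(1-\lambda)\bar\rho.$$
\end{Thm}

\subsection{Link overlaps}

Let $E_L$ be the set of edges of $\Z^2$ with both ends in $\Lambda_L$. For a finite $B\subset E$,
the {\em link overlap} of two replicas is
$$Q_B=\frac1{|B|}\sum_{e\in B}b_e(\sigma)b_e(\sigma').$$
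For any probability measure $\gamma$ on spins,
\begin{equation}\label{eq:var}
\Var_{\gamma\otimes\gamma}(Q_B)
=\frac1{|B|^2}\sum_{e,f\in B}\big(\gamma(b_eb_f)^2-\gamma(b_e)^2\gamma(b_f)^2\big)
\leq\frac2{|B|^2}\sum_{e,f\in B}|\Cov_\gamma(b_e,b_f)|.
\end{equation}

Take a subsequence along which $\E\Var_{\gamma_L\otimes\gamma_L}(Q_{E_L})$ converges to its limit
superior, and along which the construction of Sect.~\ref{ss:meta} converges to a metastate
$(J,\Gamma)$. For fixed $r$, $Q_{E_L}$ differs by $O(r/L)$ from the average of $Q_{x+E_r}$ over
$x\in\Lambda_L$, uniformly in the spins. The variance is convex, so
$$\limsup_{L\to\infty}\E\Var_{\gamma_L\otimes\gamma_L}(Q_{E_L})
\leq\E\Var_{\Gamma\otimes\Gamma}(Q_{E_r}).$$
By Theorem \ref{Thm:pure}, $\Gamma$ agrees with the pure state $\rho$ on bond variables. By
\eqref{eq:cluster} and translation invariance, $\E|\Cov_\Gamma(b_e,b_f)|$ tends to $0$ as the
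distance between $e$ and $f$ grows. Letting $r\to\infty$ in \eqref{eq:var}, we obtain:

\begin{Thm}\label{Thm:overlap}
Let the couplings on $\Z^2$ be i.i.d., real and non-constant. For free, periodic or fixed boundary
conditions on $\Lambda_L$, chosen independently of the couplings,
$$\lim_{L\to\infty}\E\Var_{\gamma_L\otimes\gamma_L}(Q_{E_L})=0.$$
\end{Thm}

\subsection{The size of the metastate}

Theorem \ref{Thm:pure} does not say that $\Gamma$ is determined by $J$. However, the dimension
bound also restricts how much $\Gamma$ can vary. Given $J$, let $\Gamma_1,\Gamma_2,\dots$ be
independent samples from the conditional law of $\Gamma$. The whole family is translation
invariant in law. By the ergodic theorem, the limits
$${\rm dist}(\Gamma_j,\Gamma_k)^2=\lim_{L\to\infty}\frac1{|E_L|}\sum_{e\in E_L}
\big(\Gamma_j(b_e)-\Gamma_k(b_e)\big)^2$$
exist almost surely. Fix $\eps\in(0,1]$ and $n\geq1$, and put $K=4n^2+2$. Let $\mathcal E$ be the
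event that $\Gamma_1,\dots,\Gamma_K$ are at pairwise distance at least $\eps$.

Choose $e_1,\dots,e_n$ independently and uniformly in $E_L$, and consider the vectors
$$v_j=\Big(\Gamma_j\Big(\prod_{i\in S}b_{e_i}\Big)\Big)_{S\subset\{1,\dots,n\}},
\qquad 1\leq j\leq K.$$
Their Euclidean norms lie in $[1,2^{n/2}]$. With probability tending to $1$ as $L\to\infty$, the
edges are distinct and form a sparse set. In that case the $v_j$ are linearly dependent, by Lemmas
\ref{Lem:wall} and \ref{Lem:dim}. The matrix $(c_{jk})$ of the cosines of their angles is then
singular and has unit diagonal. This forces $\sum_{j\neq k}|c_{jk}|\geq1$.

On the other hand, Theorem \ref{Thm:pure}, \eqref{eq:cluster} and translation invariance show that
$$v_j-\bigotimes_{i=1}^n\big(1,\Gamma_j(b_{e_i})\big)\longrightarrow0\quad\text{in probability.}$$
For $x,y\in[-1,1]$, the angle $\theta$ between $(1,x)$ and $(1,y)$ lies in $[|x-y|/2,\pi/2]$. Hence
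$0\leq\cos\theta\leq1-\theta^2/3\leq1-(x-y)^2/12$. Cosines multiply under tensor products.
Averaging over the independent edges and letting $L\to\infty$, we find
$$\P(\mathcal E)\leq K^2(1-\eps^2/12)^n\,\P(\mathcal E).$$
For $n=\lceil C_0\eps^{-2}\log(2/\eps)\rceil$, with $C_0$ a large absolute constant, this forces
$\P(\mathcal E)=0$. The same applies to any $K$ of the indices. Hence:

\begin{Thm}\label{Thm:size}
There is an absolute constant $C$ such that, for every metastate on $\Z^2$ and every
$\eps\in(0,1]$, almost surely at most $C\eps^{-4}\log^2(2/\eps)$ of the states
$\Gamma_1,\Gamma_2,\dots$ are at pairwise distance at least $\eps$.
\end{Thm}

In particular, a metastate cannot consist of infinitely many states at a common positive distance
from each other.

\section{Relations with other approaches}

\subsection{Pfaffian identities}

On a finite planar graph, Lemma \ref{Lem:Wick} is a form of the Pfaffian formula for boundary
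correlations of Groeneveld, Boel and Kasteleyn (\cite{GBK}). Switching along paths is a known way
to prove such formulae (\cite{ADTW}). The passage to \eqref{eq:square} is the usual computation for
Pfaffian $L$-ensembles (\cite{BR}). Reading the identity as conservation of arrows after a Fourier
transform comes from \cite{Dub}, and the walls of $\sigma\sigma'$ were identified with level lines
of the height function in \cite{BdT}.

What we add is that these quadratic identities hold for {\em mixtures} with the one-wall property.
Exchanging the two replicas acts on all the infinite paths at once. When there are only two such
paths, this supplies the one switching that local modifications cannot provide. A whole convex set
of measures then satisfies the same nonlinear equations, which is the source of
Lemma \ref{Lem:dim}. The uniqueness of the infinite wall is the positive temperature counterpart of
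the theorem of Newman and Stein in \cite{NS01}.

\subsection{Stochastic stability}

Sect.~\ref{ss:pure} is related to the stochastic stability of Aizenman and Contucci (\cite{AC}). It
was known that stability under random reweighting excludes nontrivial mixtures that are finite or
finite-dimensional (\cite{ArCh,ANS}). We need a quantitative version, which excludes polynomial
growth of the dimension. The bound on $\E X$ is the standard estimate of a selection bias by mutual
information (eg \cite{RZ}), with the information bounded by $\log(2d)$. Planarity enters that
section only through the value of $d$.

\subsection{Remaining questions}

The expected picture in two dimensions is that the Gibbs measure is unique at every positive
temperature. We do not prove this. Theorem \ref{Thm:pure} leaves open whether $\rho=\bar\rho$, that
is, whether there is spin glass order. It also leaves open whether the pair $\{\rho,\bar\rho\}$ is a
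function of $J$, which is the subject of the fluctuation approach of \cite{ANSW,NS24};
Theorem \ref{Thm:size} only limits its variability. Theorem \ref{Thm:overlap} concerns the link
overlap, and not the spin overlap over the whole box. Finally, our proof uses finite energy and does
not apply at zero temperature.

\end{document}
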